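# Lens spaces, topological rational balls, and the Casson–Gordon conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Casson–Gordon signature inequality holds for all topological rational homology 4-balls and for characters of any order. We also prove the conjecture of Casson and Gordon that their signatures detect the ribbon two-bridge knots. It follows that a connected sum of lens spaces bounds a topological rational ball only if it bounds a smooth one, and that a topologically slice connected sum of two-bridge knots is ribbon. In particular, the linking form does not determine topological rational homology cobordism, contrary to a conjecture recorded by Kim and Livingston.

## 1. Introduction

### Previous results

Jabuka, Robins and Wang [JRW] used Dedekind–Rademacher sums to show that $L(m^2,q)$ has at most $m$ vanishing Heegaard Floer correction terms. The bound is attained when $L(m^2,q)$ bounds a smooth rational homology ball. The underlying question is which lens spaces bound rational balls, and which invariants detect this.

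In the smooth category the answer is known. Lisca [Li1, Li2] classified the connected sums of lens spaces that bound smooth rational balls. For a single lens space of odd order, Greene [Gr] showed that Lisca's obstruction is equivalent to the one from correction terms. Neither obstruction applies to topological 4-manifolds.

The classical topological obstruction comes from the signatures

$$\sigma_{p,q}(N)=-\frac2p\sum_{k=1}^{p-1}\cot\frac{\pi k}{p}\,\cot\frac{\pi kq}{p}\,\sin^2\frac{\pi kqN}{p}.\tag{1.1}$$

Casson and Gordon [CG] proved that if the two-bridge knot $K(m^2,q)$ is ribbon, then

$$\sigma_{m^2,q}(mr)=\pm1\qquad(0<r<m).\tag{CG}$$

For a topologically slice knot, their argument gives (CG) only when $r$ has prime-power order modulo $m$. Fintushel–Stern [FS], Matić [Ma] and Ruberman [Ru] removed this restriction in the smooth category, using gauge theory. Three conjectures remained.

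1. *Condition (CG) characterizes the ribbon two-bridge knots.* This goes back to [CG]. Eisermann and Lamm [EL] verified it for odd $m<5000$.
2. *Topologically slice two-bridge knots are smoothly slice* [FM, Conjecture 1]. Prime-power signatures do not suffice. Miller [Mi] treated further examples with twisted Alexander polynomials. For connected sums there are partial results such as [LN, Ki].
3. *A rational homology sphere with Witt-trivial linking form bounds a topological rational ball* ([KL]; see also [Cha, §A.4]).

### New results

We prove the first two conjectures and disprove the third.

All manifolds are compact and oriented. A *character* is a homomorphism $\chi:H_1\to U(1)$. Write $\sigma(Y,\chi)$ for the Casson–Gordon invariant, which is the Atiyah–Patodi–Singer $\rho$-invariant up to sign.

**Theorem A.** *Let $W$ be a topological rational homology 4-ball with boundary $Y$. Let $\chi$ be a character of $W$ that is nontrivial on $Y$. Then*

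$$|\sigma(Y,\chi)|\le 1+\dim H^1(Y;\mathbb C_\chi).$$

There is no hypothesis on the order of $\chi$ or on $\pi_1(W)$.

**Theorem B.** *Let $m\ge2$ and $\gcd(q,m)=1$. Then (CG) holds if and only if one of $\pm q^{\pm1}$ is congruent modulo $m^2$ to one of the following:*

- *(a) $km+1$, where $\gcd(k,m)\in\{1,2\}$;*
- *(b) $d(m\pm1)$, where $1<d<m$ and $d$ divides $2m\mp1$;*
- *(c) $d(m\pm1)$, where $1<d<m$, $d$ is odd, and $d$ divides $m\pm1$.*

**Theorem C.** *A connected sum of lens spaces bounds a topological rational homology ball if and only if it bounds a smooth one. A connected sum of two-bridge knots is topologically slice if and only if it is ribbon.*

Thus the subgroup of the smooth concordance group generated by two-bridge knots injects into the topological concordance group. In particular, Lisca's determination of their concordance orders holds topologically.

**Corollary D.**

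1. *Connected sums of lens spaces that are topologically integer homology cobordant are orientation-preservingly homeomorphic.*
2. *The lens spaces $L(m^2,1)$, $m\ge3$, are linearly independent in the topological rational homology cobordism group. Hence the map from this group to the Witt group $W(\mathbb Q/\mathbb Z)$ has a kernel of infinite rank.*
3. *For odd $m$, $L(m^2,q)$ bounds a topological rational ball if and only if it has $m$ vanishing correction terms.*

Part 1 was known for single lens spaces of prime-power order [GL].

The proof of Theorem A follows the strategy of counting reducible flat connections from [FS, Ma, Ru]. We replace the instanton equation by a finite-dimensional equation that makes sense on a topological manifold. For this we use an idea from the work of Borisov–Joyce [BJ] and Oh–Thomas [OT] on Calabi–Yau fourfolds: an isotropic vector vanishes as soon as its positive part does. Theorem B is proved with sawtooth sums and the three-gap theorem.

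We use the following constructions.

**(L1)** [Li2, §3] Let $\nu\ge2$, $0<k<m$ and $\gcd(k,m)=1$. A ribbon move turns $K(m^2\nu,m\nu k+1)$ into the split union of $K(\nu,1)$ and an unknot. Consequently $L(m^2\nu,m\nu k+1)$ is smoothly rational homology cobordant to $L(\nu,1)$.

**(L2)** [Li1] The lens spaces listed in Theorem B bound smooth rational balls, and for odd $m$ the corresponding knots are ribbon. (The case $\gcd(k,m)=2$ reduces to $L(4,1)$ by (L1) with $\nu=4$.)

## 2. The signature inequality

We normalize $\sigma$ by the formula

$$\sigma(\partial W,\chi)=\operatorname{sign}_\chi W-\operatorname{sign}W$$

of [APS]. This formula also holds for topological $W$. Indeed, $W$ becomes smoothable after connected sum with a suitable closed simply connected manifold [FQ, §8.6], and this does not change the right side. The invariant $\sigma$ is additive under connected sum and vanishes for the trivial character.

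Theorem A is the case $k=1$ of the next result.

**Theorem 2.1.** *Let $W$ be a connected topological 4-manifold with $b_1(W)=b_2(W)=0$ and boundary components $Y_1,\dots,Y_k$, where $k\ge1$. Let $\chi$ be a character of $W$ that is nontrivial on each $Y_i$. Suppose that no character of $W$ agrees with $\chi$ on a nonempty proper subset of the components and is trivial on the rest. Then*

$$|\operatorname{sign}_\chi W|\le 2-k+\eta,\qquad \eta=\dim H^1(\partial W;\mathbb C_\chi).$$

### 2.1 A finite model

Put $Y=\partial W$. Obtain $V$ from $-W$ by surgery on loops that normally generate the kernel of $\chi$ in $\pi_1(W)$. Then $\chi$ extends over $V$ and $\pi_1(V)$ is finite, so

$$H^1(V;\mathbb R)=H^1(V;\mathbb C_\chi)=0.\tag{2.1}$$

After connected sum of $V$ with a closed simply connected manifold, $X=W\cup_YV$ is smoothable. Fix a smooth structure, a metric, and an extension of $\chi$ to $X$. The smooth structure is used only in Lemma 2.3.

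Choose a finite simplicial complex $K=K_W\cup K_V$ homotopy equivalent to the triad $(X;W,V)$, with $K_W\cap K_V=K_1\sqcup\dots\sqcup K_k$ corresponding to $Y$. Order the vertices. Fix a cycle $[K]$ representing the fundamental class, and a cocycle $(\chi_{ab})$ representing $\chi$.

A *connection* $g$ assigns to each edge an element $g_{ab}=g_{ba}^{-1}\in U(2)$ with $\det g_{ab}=\chi_{ab}$. We require $g$ to agree on $K_V$ with $g^0=\operatorname{diag}(\chi,1)$. The space $\mathcal A$ of connections is a product of copies of $SU(2)$.

Call $g$ *flat* if $h_{abc}=g_{ab}g_{bc}g_{ca}$ equals $1$ on every triangle. Let $\mathcal F\subset\mathcal A$ be the compact set of flat connections.

Let $C^i$ be the space of $\mathfrak{su}(2)$-valued $i$-cochains vanishing on $K_V$, with its invariant inner product. The value on a simplex is regarded as based at its first vertex. Define

$$(d_gx)_{a_0\dots a_{i+1}}=\operatorname{Ad}(g_{a_0a_1})x_{a_1\dots a_{i+1}}+\sum_{j\ge1}(-1)^jx_{a_0\dots\hat a_j\dots a_{i+1}},$$

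$$(x\cup_gy)_{a_0\dots a_{i+j}}=\langle x_{a_0\dots a_i},\operatorname{Ad}(g_{a_0a_i})y_{a_i\dots a_{i+j}}\rangle .$$

For $x\in C^2$ put $Q_g(x)=(x\cup_gx)[K]$. When $g$ is flat, $(C^*,d_g)$ computes $H^*(W,Y;\operatorname{ad}g)$, and $Q_g$ induces the intersection form.

The *curvature* $F(g)\in C^2$ is given by $F_{abc}=\frac12(h_{abc}-h_{abc}^{-1})$. In a neighbourhood of $\mathcal F$, its zero set is $\mathcal F$.

**Lemma 2.2.** *As $g$ approaches $\mathcal F$, we have $d_gF=O(|F|^2)$ and $Q_g(F)=o(|F|^2)$.*

*Proof.* On any one simplex, change gauge so that the edges at its first vertex carry $1$. Then $g=\exp\xi$ on that simplex, with $\xi=O(|F|)$. If $d$ is the untwisted coboundary, then $F=d\xi+O(|F|^2)$ and $d_g=d+O(|F|)$. This proves the first estimate. It also shows that the Leibniz rule for $x\cup_gy$ holds up to an error $O(|F||x||y|)$.

Now let $g(t)$ be a real-analytic arc with $g(0)$ flat and $F(g(t))=t^nf+O(t^{n+1})$, where $f\ne0$. Put $b=\dot gg^{-1}\in C^1$. Differentiating $h_{abc}$ gives $\dot F=d_gb+O(|F|)$. Therefore

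$$\frac{d}{dt}Q_g(F)=(d_gb\cup_gF+F\cup_gd_gb)[K]+O(|F|^2)=O(|F|^2).$$

The last equality uses the Leibniz rule, the first estimate, and the fact that $[K]$ is a cycle. Integrating gives $Q_g(F)=O(t^{2n+1})$, so $Q_{g(0)}(f)=0$.

Suppose the second estimate fails. Then the semialgebraic set $\{(g,F/|F|):F\ne0\}$ has a limit point $(g_*,f_*)$ with $g_*$ flat and $Q_{g_*}(f_*)\ne0$. By the curve selection lemma [BCR, §8.1], this point is the limit of an analytic arc in the set. This contradicts the previous paragraph. ∎

The circle acts on $\mathcal A$ and on $C^*$ by conjugation with $\operatorname{diag}(z,1)$. It splits $\mathfrak{su}(2)=\mathbb R\oplus\mathbb C$ into parts of weights $0$ and $1$. For every diagonal flat connection, the weight-zero complex is the same complex $C^*_{\mathbb R}$, which computes $H^*(W,Y;\mathbb R)$.

### 2.2 Rank and orientation

For flat $g$ let $Z_g=\ker(d_g:C^2\to C^3)$. Let $\mathcal P_g$ be the set of subspaces $P\subset Z_g$ of maximal dimension on which $Q_g\ge0$.

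Every such $P$ contains the radical of $Q_g|_{Z_g}$, and hence contains $d_gC^1$. Modulo the radical, these subspaces are the graphs of the linear maps of norm at most $1$ from a maximal positive subspace to its orthogonal complement. So $\mathcal P_g$ is connected.

If $g$ is diagonal, we can choose $P=P^0\oplus P^1$ invariant under the circle. Since $H^2(W,Y;\mathbb R)=0$, its weight-zero part is always $P^0=dC^1_{\mathbb R}$.

**Lemma 2.3.** *The dimension $r$ of $P\in\mathcal P_g$ does not depend on $g\in\mathcal F$. The spaces $P$ can be oriented continuously in $(g,P)$ with the following property. For diagonal $g$ and invariant $P$, the orientation is the product of one fixed orientation of $P^0$ and the complex orientation of $P^1$.*

*Proof.* We use Donaldson's orientation theorem [Do, Corollary 3.22 and Proposition 3.25]. For a $U(2)$-bundle on a closed smooth 4-manifold, it says the following.

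- The determinant line of the operators $d_A^*\oplus d_A^+$ on the adjoint bundle is orientable over the space of connections, invariantly under the gauge group.
- Fix an orientation of the untwisted determinant line. A splitting $L_1\oplus L_2$ then gives an orientation, using the complex structure on $L_1\otimes L_2^*$. The orientations from two splittings differ by the sign $(-1)^{(c_1(L_1)-c_1(L_1'))^2}$.

*Step 1: passing from $W$ to $X$.* Fix a circle-invariant maximal positive definite space $P_V$ of 2-cocycles of $(K,K_W)$. It does not depend on $g$. Write $C^*(K)$ for absolute cochains, and put

$$\widehat P=P+P_V+d_gC^1(K).$$

We claim that $\widehat P/d_gC^1(K)$ is a maximal nonnegative subspace of $H^2(X;\operatorname{ad}g)$.

Let $I$ and $I'$ be the images in this group of $H^2(X,V)$ and $H^2(X,W)$. By Poincaré duality $I'=I^\perp$. So the positive index of $H^2(X;\operatorname{ad}g)$ is

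$$b^+(I)+b^+(I')+\dim(I\cap I').$$

The image of $P$ has dimension $b^+(I)+\dim(I\cap I')$. The image of $P_V$ has dimension $b^+(I')$, is orthogonal to $I$, and meets $I$ trivially. This proves the claim.

Restriction to $K_V$ gives an exact sequence

$$0\to P\to\widehat P\to d_{g^0}C^1(K_V)\oplus P_V\to0.\tag{2.2}$$

To see this, suppose that $x+v+d_gy$ restricts to zero, where $x\in P$ and $v\in P_V$. Then $v$ is exact on $K_V$, so it has square zero and must vanish. By (2.1), $y|_{K_V}$ is then exact. Hence $d_gy\in d_gC^1\subset P$.

The last term of (2.2) is a fixed vector space.

*Step 2: comparison with the elliptic complex.* Pull back the open stars of $K$ to an open cover of $X$, and choose a smooth partition of unity. A flat $g$ supplies transition functions for a flat bundle on $X$.

The Čech–de Rham map is a chain map $C^*(K)\to\Omega^*(X;\operatorname{ad}g)$. It is continuous in $g$ and induces an isomorphism on cohomology that respects products. Following it by self-dual projection in degree two gives a chain map

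$$\big(C^0(K)\to C^1(K)\to\widehat P\big)\longrightarrow\big(\Omega^0\to\Omega^1\to\Omega^+\big).$$

This map is a quasi-isomorphism. In degrees $0$ and $1$ that is Hodge theory. In degree $2$ it holds because a maximal nonnegative subspace projects isomorphically onto the self-dual harmonic forms.

All these flat bundles are isomorphic as $U(2)$-bundles, since they have the same determinant and $c_2=0$. So the index of the elliptic complex is constant. By (2.2), $\dim P$ is constant.

The quasi-isomorphism and (2.2) identify $\det P$ with the determinant line of the elliptic complex, up to a fixed line and continuously in $(g,P)$. Donaldson's orientation therefore orients $P$.

For diagonal $g$ and invariant $P$, all the maps above are circle-equivariant. Their weight-zero parts do not depend on $g$, and their weight-one parts are complex linear. Flat line bundles have torsion first Chern class, so all diagonal flat connections induce the same Donaldson orientation. This proves the last assertion. ∎

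### 2.3 The obstruction bundle

For $\epsilon,\Lambda>0$, define a quadratic form on $C^2$ by

$$S_g(x)=Q_g(x)+\epsilon|x|^2-\Lambda|d_gx|^2.$$

For flat $g$, it is positive definite on each $P\in\mathcal P_g$.

Take the sum of a maximal $Q_g$-negative subspace of $Z_g$ and a complement to $Z_g$ in $C^2$. This sum has codimension $r$, and $S_g$ is negative definite on it when $\epsilon$ is small and $\Lambda$ is large. This persists for nearby $g$, smaller $\epsilon$ and larger $\Lambda$.

By compactness, we can fix $\epsilon$ and $\Lambda$ so that $S_g$ is nondegenerate with positive index $r$ for all $g$ near $\mathcal F$. Let $E_g$ be the sum of its positive eigenspaces. These spaces form a smooth vector bundle $E$ near $\mathcal F$. Let $s(g)$ be the orthogonal projection of $F(g)$ to $E_g$.

If $s(g)=0$, then $S_g(F)\le0$. But Lemma 2.2 gives $S_g(F)>0$ for non-flat $g$ close to $\mathcal F$. So on a small neighbourhood of $\mathcal F$,

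$$s^{-1}(0)=\mathcal F.$$

For $P\in\mathcal P_g$, the projection $P\to E_g$ is an isomorphism, so it orients $E_g$. This orientation does not depend on $P$, because $\mathcal P_g$ is connected. It is continuous in $g$, because the space of pairs $(g,P)$ is compact and therefore maps to $\mathcal F$ by a quotient map. The orientation extends to a neighbourhood of $\mathcal F$.

### 2.4 Proof of Theorem 2.1

Let $\mathcal G$ be the group of maps $u$ from the vertices of $K_W$ to $SU(2)$ that equal $1$ on $K_1$ and are constant and diagonal on each $K_i$. It acts by $g_{ab}\mapsto u_ag_{ab}u_b^{-1}$ on the edges of $K_W$, and leaves all other edges unchanged.

This group is compact and connected, and it acts freely. So $\mathcal M=\mathcal A/\mathcal G$ is a closed oriented manifold. The circle action, $E$ and $s$ all descend to the quotient.

*Fixed zeros.* Suppose that the class of a flat $g$ is fixed by some $z\ne1$. Then $g|_{K_W}$ has a parallel automorphism that equals $\operatorname{diag}(z,1)$ on $K_1$ and is diagonal on every $K_i$.

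The $z$-eigenline of this automorphism is a flat line bundle on $W$. Over each $K_i$ it is a coordinate axis, so its holonomy there is $\chi$ or $1$. By the hypothesis of the theorem, it is the first axis over every $K_i$. Hence $g$ is $\mathcal G$-equivalent to a diagonal connection. There is at least one fixed zero, namely $[g^0]$.

At a diagonal flat $g$ we have $T\mathcal M=C^1/\operatorname{Lie}\mathcal G$. Since $H^1(W;\mathbb R)=0$, the weight-zero part of $\operatorname{Lie}\mathcal G$ maps onto the cocycles in $C^1_{\mathbb R}$. So the weight-zero part of the derivative of $s$ is the isomorphism

$$C^1_{\mathbb R}/\ker d\to P^0\to E^0,$$

where $E^0$ is the weight-zero part of $E_g$. This map is the same at all diagonal flat connections.

Thus the fixed zeros are nondegenerate zeros of $s$ on the fixed locus, and there are finitely many of them. Give the weight-one parts their complex orientations. By Lemma 2.3, all the fixed zeros then have the same sign.

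*Localization.* Write $\dim\mathcal M-r=2\mu$. Pull back by $s$ an equivariant Thom form of $E$ supported close to the zero section. The result is an equivariantly closed form of degree $r$, with compact support near $\mathcal F/\mathcal G$.

Its integral is a polynomial in the degree-two equivariant parameter $t$. By the localization formula [AB], this integral equals

$$\pm\,\#\{\text{fixed zeros}\}\cdot t^{-\mu}.$$

Therefore $\mu\le0$.

*The value of $\mu$.* We compute at $g^0$, with coefficients in $\mathbb C_\chi$. Let $a=\dim H^1(W,Y)$ and $a'=\dim H^1(W)$. Let $b^+,b^-,b^0$ be the positive index, negative index and nullity of the form on $H^2(W,Y)$. Counting weight-one dimensions gives

$$\mu=a-b^+-b^0.$$

Since $H^0(Y;\mathbb C_\chi)=0$, the exact sequence of the pair gives $b^0=\eta+a-a'$. The Euler characteristic of $W$ is $2-k$, so duality gives

$$2-k=-a+b^++b^-+b^0-a'.$$

Combining these three equations,

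$$2\mu=k-2-\eta-\operatorname{sign}_\chi W.$$

Thus $-\operatorname{sign}_\chi W\le2-k+\eta$. Reversing the orientation of $W$ gives the other inequality. ∎

## 3. Signatures of lens spaces

The characters of $L(p,q)$ can be identified with $\mathbb Z/p$ so that their invariants are given by (1.1), up to a universal sign [APS, CG]. From (1.1), $\sigma_{p,q}$ is an even function on $\mathbb Z/p$, and

$$\sigma_{p,-q}=-\sigma_{p,q},\qquad\sigma_{p,q}(N)=\sigma_{p,q^{-1}}(qN).\tag{3.1}$$

Let $((x))$ be the sawtooth function, equal to $\{x\}-\frac12$ for $x\notin\mathbb Z$ and to $0$ on $\mathbb Z$. Let $\sum''$ denote a sum whose two end terms have weight $\frac12$. The identities

$$((a/p))=-\frac1{2p}\sum_{k=1}^{p-1}\cot\frac{\pi k}p\,\sin\frac{2\pi ka}p,\qquad {\sum_{l=0}^{N}}''\sin 2lx=\cot x\,\sin^2Nx$$

give

$$\sigma_{p,q}(N)=4{\sum_{l=0}^N}''((lq/p)).\tag{3.2}$$

Pairing $l$ with $N-l$, we obtain for $0<N<p$

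$$\sigma_{p,q}(N)=2N\{Nq/p\}-1-2\,\#\big\{0<l<N:\{lq/p\}<\{Nq/p\}\big\}.\tag{3.3}$$

The next lemma is classical. We include a short proof.

**Lemma 3.1.** *If $\sigma_{p,q_1}(N)=\sigma_{p,q_2}(uN)$ for some unit $u$ and all $N$, then $q_1\equiv q_2^{\pm1}\pmod p$.*

*Proof.* Put $(a,b)=(u,uq_1^{-1})$ and $(c,d)=(1,q_2^{-1})$. Comparing Fourier coefficients in (1.1) gives

$$\cot\frac{\pi ka}p\cot\frac{\pi kb}p=\cot\frac{\pi kc}p\cot\frac{\pi kd}p\qquad(k\not\equiv0).$$

Clearing denominators shows that

$$(\zeta^a+\zeta^b)(1+\zeta^{c+d})=(\zeta^c+\zeta^d)(1+\zeta^{a+b})$$

for every $p$-th root of unity $\zeta$. So $\{a,b,a+c+d,b+c+d\}=\{c,d,a+b+c,a+b+d\}$ as multisets in $\mathbb Z/p$.

It follows that $a\in\{c,d\}$ or $b\in\{-c,-d\}$. By the symmetries of the cotangent identity, we may assume $a=c$. Then $\{b,2a+d\}=\{d,2a+b\}$. So $b=d$ or $p=2$, and in the latter case $b=d$ as well. Thus $\{a,b\}=\pm\{c,d\}$, which gives the result. ∎

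Now let $p=m^2\nu$ with $m\ge2$ and $\nu\ge1$, and write $\sigma=\sigma_{p,q}$. Put

$$h=m\nu,\qquad y_l=h\{lq/p\},\qquad n=y_h=\nu\,(q\bmod m).$$

The numbers $y_0,\dots,y_h$ are distinct, and $y_l$ is an integer exactly when $m\mid l$. Call an index $0<l<h$ *low* if $y_l<n$.

By (3.3), $\sigma$ takes odd integer values at the nonzero multiples of $h$ in $\mathbb Z/p$. If $|\sigma(h)|=1$, we may replace $q$ by $-q$ to arrange $\sigma(h)=1$. We then call $q$ *normalized*. By (3.3), a normalized $q$ has exactly $n-1$ low indices.

Let $\mathcal N(y)$ count the indices $0<l<h$ with $y_l<y$, where an index with $y_l=y$ counts $\frac12$.

**Lemma 3.2.** *Let $q$ be normalized, let $r\in\mathbb Z$, and put $y=(-rq\bmod h)$. Then*

$$\frac{\sigma(mr+h)-\sigma(mr)}4=\begin{cases}\mathcal N(y)-y+\frac12,&0<y<n,\\ \mathcal N(y)-y+1,&n<y<h.\end{cases}$$

*Proof.* By (3.2), the left side is ${\sum}''_{0\le l\le h}\big(\big((y_l-y)/h\big)\big)$. Let $H$ be the Heaviside function, with $H(0)=\frac12$. The $l$-th term equals $(y_l-y)/h-\frac12+H(y-y_l)$.

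So the sum is $c-y+\sum''H(y-y_l)$ for a constant $c$. Taking $r=0$ and using $\sigma(h)=1$ gives $c=0$. ∎

**Lemma 3.3.** *Let $\nu\ge2$ and let $q$ be normalized. Suppose that $\sigma(mr+h)=\sigma(mr)$ whenever $\nu\nmid r$. Then $q\equiv m\nu k+1\pmod p$ with $\gcd(k,m)=1$. Moreover, $\sigma(mr)=\sigma_{\nu,1}(r)$ for $0<r<\nu$.*

*Proof.* Consider the integers $0<y<n$ with $\nu\nmid y$. By Lemma 3.2, $\mathcal N(y)\notin\mathbb Z$ for each of them. So each is one of the $\nu-1$ numbers $y_{mr}=(rq\bmod h)$, $0<r<\nu$.

This forces $n=\nu$, and the indices $m,2m,\dots,(\nu-1)m$ are all the low indices.

Put $q_0=(q\bmod h)$, so that $q_0<\nu$. Since $h\ge2\nu$, induction gives $y_{mr}=rq_0<\nu$ for $0<r<\nu$. Hence $q_0=1$ and $q=hk+1$.

If $\gcd(k,m)>1$, then $l=m/\gcd(k,m)$ would be a further low index. So $\gcd(k,m)=1$.

Finally, (3.3) gives $\sigma(mr)=2r^2/\nu-2r+1=\sigma_{\nu,1}(r)$. ∎

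## 4. Proof of Theorem B

Suppose first that $q$ is in the list. Then $L(m^2,q)$ bounds a rational ball by (L2). The characters that extend over it form the unique subgroup of order $m$. Theorem A and the oddness of the signatures give (CG).

Conversely, assume (CG). We use the notation of Section 3 with $\nu=1$ and $q$ normalized. Thus $n=(q\bmod m)$. Put $\theta=n/m$.

If $n=1$, write $q=km+1$. An index $l$ is low exactly when $m\mid lk$. There are no low indices, so $\gcd(k,m)=1$ and we are in case (a). From now on, $n>1$.

### 4.1 The positions of the low points

Let $1\le r\le m-2$. By Lemma 3.2, the difference $\sigma(m(r+1))-\sigma(mr)$ is $2$ modulo $4$ if $(-rn\bmod m)<n$, and is $0$ modulo $4$ otherwise. The first alternative means that $\lfloor(r+1)\theta\rfloor>\lfloor r\theta\rfloor$. So (CG) gives

$$\sigma(mr)=(-1)^{\lfloor r\theta\rfloor}\qquad(0<r<m).\tag{4.1}$$

Since $\sigma$ is even, the case $r=m-1$ shows that $n$ is odd.

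Substitute (4.1) back into Lemma 3.2. For integers $n\le y\le m$ we have $\mathcal N(y)=y-1$; the two endpoint cases are the counts already known. For $0<y<n$, write $y=\mu m-rn$ with $0<\mu<n$. Then

$$\mathcal N(y)=\begin{cases}y-1,&\mu\text{ odd},\\ y,&\mu\text{ even}.\end{cases}\tag{4.2}$$

For $0<l<m$, let $j(l)$ be the rank of $y_l$ among $y_1,\dots,y_{m-1}$. Let $k(l)$ be the number of low indices that are at most $l$. We claim that

$$y_l-j(l)=l\theta-k(l).\tag{4.3}$$

The indicator of the condition $y_i<y_l$ equals $(y_{i-l}-y_i+y_l)/m$. Summing over $0\le i<m$ gives

$$j(l)=y_l+\frac1m\sum_{i=1}^l(y_{-i}-y_{m-i}).$$

The $i$-th summand is $m-n$ if $i$ is low, and $-n$ otherwise. This proves (4.3).

For $0<j<n$, define $e(j)=y_l-j$, where $l$ is the low index of rank $j$. Put $e(0)=e(n)=0$. The symmetry $l\mapsto m-l$ gives $e(n-j)=-e(j)$.

We have $\mathcal N(y)\ge y-1$ for all integers $1\le y\le m$, so the quantity (4.3) is always less than $1$. Passing from $l-1$ to a low index $l$ changes it by $\theta-1$, where its value at $l=0$ is taken to be $0$. Hence $e(j)<\theta$, and by symmetry

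$$|e(j)|<\theta.\tag{4.4}$$

Call $0<j<n$ *positive* or *negative* according to the sign of $e(j)$, which is nonzero. Choose $w$ with $2mw\equiv-1\pmod n$, and put $x(j)=\{jw/n\}$. In (4.2) we have $n-\mu\equiv2yw\pmod n$. Therefore

$$j\text{ is positive}\iff x(j)<\tfrac12.\tag{4.5}$$

### 4.2 Choosing between $q$ and its inverse

By (3.1), $q^{-1}$ also satisfies (CG). Let $n'$ be the residue modulo $m$ of the normalized one of $\pm q^{-1}$. Exchanging the two if necessary, we may assume $3\le n\le n'$.

Write $nn'=bm\pm1$. We claim that $b$ is even. By (3.1) and (4.1), the parity of

$$\lfloor rn/m\rfloor+\lfloor(rn\bmod m)\,n'/m\rfloor$$

is the same for all $0<r<m$. As $n'$ is odd, this is the parity of $\lfloor rnn'/m\rfloor$. Comparing $r=1$ and $r=2$ proves the claim.

Put $\varepsilon=b/2n$, which lies in $(0,\frac12)$. Then one of the following holds modulo $1$:

$$\frac wn\equiv\varepsilon=\frac{nn'-1}{2mn},\qquad\text{or}\qquad-\frac wn\equiv\varepsilon=\frac{nn'+1}{2mn}.$$

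The index $1$ is positive in the first case and negative in the second. Since $n'\ge n\ge3$, we obtain two facts.

- **(E1)** If $1$ is negative, then $\varepsilon>\theta/2$.
- **(E2)** If $\theta>\frac12$, then $\varepsilon>\frac14$. In that case no three consecutive indices have the same sign.

### 4.3 The three steps

Consider the lattice

$$\mathcal L=\{(l,y):l\in\mathbb Z,\ y\equiv lq/m \pmod m\},$$

which has covolume $m$. List its points in $[0,m]\times[0,n]$ from left to right:

$$P_0=(0,0),\quad P_1,\ \dots,\ P_{n-1},\quad P_n=(m,n).$$

The interior points correspond to the low indices. Let $j_k$ be the rank of $P_k$ by height, with $j_0=0$ and $j_n=n$.

The three-gap theorem for return times [Sl] gives a basis $v_1=(r_1,\alpha)$, $v_2=(r_2,-\beta)$ of $\mathcal L$, with $r_1,r_2,\alpha,\beta>0$, that has the following property. The step $P_{k+1}-P_k$ from a point of height $y$ is

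- $v_1$ if $y+\alpha\le n$;
- $v_2$ if $y\ge\beta$;
- $v_3=v_1+v_2$ for the heights in between.

The first step is $v_1$, and by symmetry so is the last. Put $r_3=r_1+r_2$. By (4.3), a step $v_i$ changes $e$ by

$$\Delta_i=r_i\theta-1.$$

At least two different steps occur, since $n\nmid m$.

### 4.4 Exactly two steps occur

The two steps $v,v'$ form a basis of $\mathcal L$. Define integer-valued homomorphisms on $\mathcal L$ by

$$\kappa(v)=\kappa(v')=1,\qquad\lambda(l,y)=l\theta-y,\qquad\xi(l,y)=ln-m\kappa(l,y).$$

By (4.3), $\lambda(P_k)=k-j_k$ and $\xi(P_k)=m\,e(j_k)$. Both homomorphisms vanish at $P_n$, so $\xi=\tau\lambda$ for some rational $\tau$.

Since $\kappa(P_n)=n$, we have $\lambda(v-v')=\det(v-v',P_n)/m=\pm n$. Also $n$ divides $\xi(v-v')$. So $\tau$ is an integer, and $j_k\equiv ck\pmod n$ for some $c$. The ranks form a permutation, so $c$ is a unit.

Evaluating at $P_1$ and using (4.4) gives

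$$\tau(1-c)\equiv-m\pmod n,\qquad|\tau|\,|1-j_1|<n.\tag{4.6}$$

In particular, $c-1$ is a unit and $0<|\tau|<n$. Let $s=\pm1$ be the sign of $\tau$.

For $0<k<n$, write $\langle a\rangle=((ak/n))$. Then $\langle1\rangle+\langle-c\rangle+\langle c-1\rangle$ is half the sign of $k-j_k$. By (4.5), $2\langle cw\rangle+\langle-2cw\rangle$ is minus half the sign of $e(j_k)$. Thus, for all $k$,

$$\langle s\rangle+\langle-sc\rangle+\langle s(c-1)\rangle+2\langle cw\rangle+\langle-2cw\rangle=0.$$

We now use the terminal lemma ([MS]; [Re, Theorem 5.4]): if the $a_i$ are units modulo $n$ and $\sum_i((a_ik/n))=0$ for all $k$, then the $a_i$ can be grouped into pairs with sum zero.

No two of $cw,cw,-2cw$ have sum zero. Hence

$$\{s,-sc,s(c-1)\}=\{-cw,-cw,2cw\}$$

as multisets. Two entries on the left must agree, which leaves three possibilities modulo $n$.

- **$c\equiv2$.** Then $s\equiv-2w$, so $m\equiv s$. By (4.6), $\tau\equiv s$, and so $\tau=s$.
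- **$2c\equiv1$.** Then $s\equiv w$, so $2m\equiv-s$. Again (4.6) gives $\tau=s$.
- **$c\equiv-1$.** We may assume $n\ge5$, since for $n=3$ this is the first possibility. Here $s\equiv w$, so $2m\equiv-s$. As $j_1=n-1$, (4.6) gives $\tau=s$ and $2s\equiv-m$. Then $n\mid3$, a contradiction.

So $\xi=s\lambda$. Evaluating at $(1,q/m)$ gives

$$q\equiv-s\,n(m-s)\pmod{m^2}.$$

Here $n$ is odd and divides $m-s$ or $2m+s$. This is case (c) or (b), with $d=n$.

### 4.5 All three steps occur

Suppose that $v_1,v_2,v_3$ occur $A,B,C$ times respectively. Then $A\ge2$, $B,C\ge1$, and

$$n=A+B+C,\qquad m=r_1A+r_2B+r_3C.$$

By §4.3 and the symmetry $P\mapsto P_n-P$, the steps act on ranks by the translations

$$v_1:[0,A-1]\to[B+C+1,n],$$
$$v_3:[A,A+C-1]\to[B+1,B+C],$$
$$v_2:[A+C,n-1]\to[1,B].$$

Using $e(n-j)=-e(j)$, we get three relations.

- **(T1)** $e(j+B+C+1)=e(j)+\Delta_1$ for $0\le j\le A-1$.
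- **(T2)** $e(j)+e(j')=\Delta_2$ if $j+j'=B+1$ and $j,j'\ge1$.
- **(T3)** $e(j)+e(j')=\Delta_3$ if $j+j'=2B+C+1$ and $j,j'\ge B+1$.

Together with (4.4), these have three consequences that we use repeatedly.

- The index $B+C+1$ has the sign of $\Delta_1$.
- If $\Delta_2<-\theta$, then $1,\dots,B$ are negative.
- If $\Delta_3>\theta$, then $B+1,\dots,B+C$ are positive.

Put $\delta=1/2n$. The number $\varepsilon$ and all values of $x$ are multiples of $2\delta$. The multiples of $2\delta$ nearest to $\frac12$ are $\frac12\pm\delta$. Since $m\equiv(r_2-r_1)B+r_2C$ and $2mw\equiv-1$ modulo $n$,

$$x\big((r_2-r_1)B+r_2C\big)=\tfrac12-\delta.\tag{4.7}$$

By (4.4), $|\Delta_1|<\theta$ and $|\Delta_2|,|\Delta_3|<2\theta$. Therefore

$$|r_1-1/\theta|<1,\qquad r_2>1/\theta-2,\qquad r_1+r_2<1/\theta+2.$$

In particular $r_2\le2$. Also $\gcd(r_1,r_2)=1$, because $v_1,v_2$ is a basis. Exactly six cases remain.

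In Cases 1–3 we have $\Delta_2<-\theta$. So $1,\dots,B$ are negative, $w/n\equiv-\varepsilon$, and $B\varepsilon<\frac12$. An index $j$ is then negative exactly when $\{j\varepsilon\}<\frac12$.

**Case 1: $(r_1,r_2)=(3,2)$ and $\frac14<\theta<\frac13$.** The indices $B+1,\dots,B+C$ are positive, and $B+C+1$ is negative. Thus

$$B\varepsilon<\tfrac12<(B+1)\varepsilon,\qquad(B+C)\varepsilon<1<(B+C+1)\varepsilon.$$

So $C=B$ or $C=B+1$. By (4.7), $(2C-B)\varepsilon\equiv\frac12+\delta$. For $C=B$ this contradicts $B\varepsilon<\frac12$. For $C=B+1$ it contradicts $\frac12+\delta<(B+2)\varepsilon<\frac32$.

**Case 2: $(r_1,r_2)=(3,1)$ and $\frac13<\theta<\frac12$.** The indices $B+1,\dots,B+C+1$ are positive. So $(B+1)\varepsilon>\frac12$ and $(B+C+1)\varepsilon<1$, which gives $C\le B$.

By (4.7), $(2B-C)\varepsilon=\frac12-\delta$. This forces $C=B$. But then $(2B+1)\varepsilon=1-2\delta+\varepsilon\ge1$, a contradiction.

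**Case 3: $(r_1,r_2)=(2,1)$ and $\frac13<\theta<\frac12$.** Here $m=2n+C-B$, and (4.7) gives $(C-B)\varepsilon\equiv\frac12+\delta$.

Put $R=\lfloor1/(2\varepsilon)\rfloor\ge B$. The indices $1,\dots,R$ are negative. Since $\Delta_1<0$, the index $A-1$ is positive, so $R<A-1$. By (T1), $B+C+1+j$ is negative for $0\le j\le R$.

With $z=\delta+(2B+1)\varepsilon$, this says that $\{z+j\varepsilon\}>\frac12$ for $0\le j\le R$. As $0<z<\frac32$ and $\varepsilon<\frac12$, it follows that

$$(2B+1+R)\varepsilon<1.$$

By (E1), $\varepsilon>\frac16$. Hence $B=1$ and $\varepsilon<\frac14$. It follows that $R=2$ and $\varepsilon<\frac15$.

Then $n\ge7$, and $\theta<\frac25$ by (E1). So $C-1=m-2n>n/2$, and $C\ge5$.

The index $6$ is negative, because $1<6\varepsilon<\frac65$. The index $C-3$ is negative, because $(C-3)\varepsilon\equiv\frac12+\delta-2\varepsilon$. This contradicts (T3), since $\Delta_3>0$.

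In Cases 4–6 we have $\theta>\frac12$, so (E2) applies.

**Case 4: $(r_1,r_2)=(2,1)$ and $\theta>\frac12$.** The indices $B+1,\dots,B+C+1$ are positive, so $C=1$ by (E2).

If $1$ were positive, (T1) would make $B+3$ positive, contradicting (E2). So $w/n\equiv-\varepsilon$.

By (4.7), $(B+1)\varepsilon\equiv\frac12-\delta+2\varepsilon$. This number lies in $[1,\frac32)$. So $B+1$ is not positive, a contradiction.

**Case 5: $(r_1,r_2)=(1,2)$ and $\theta>\frac12$.** The indices $B+1,\dots,B+C$ are positive, so $C\le2$. The index $B+C+1$ is negative, while $x(B+2C)=\frac12-\delta$ by (4.7). Thus $C=2$ and $B+4$ is positive.

Since $\Delta_1<0$, (T1) shows that $1$ is positive. So $w/n\equiv\varepsilon$, and $x(B+2)=\frac32-\delta-2\varepsilon>\frac12$. This contradicts the positivity of $B+2$.

**Case 6: $(r_1,r_2)=(1,1)$ and $\theta>\frac12$.** Here $m=n+C$, $\Delta_1=\Delta_2<0<\Delta_3$, and $x(C)=\frac12-\delta$.

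Suppose $C=1$. Then $q=km-1$ for some $k$, and exactly one index $0<l<m$ is not low. An index fails to be low exactly when $m\mid lk$. So $\gcd(k,m)=2$, and we are in case (a).

Now suppose $C\ge2$. Put $D=B+1$ and $z=x(D)$. The index $D+C$ is negative, so $z<\frac12$. By (T2),

$$z\le x(j)\qquad(1\le j\le D),\tag{4.8}$$

since otherwise $j$ and $D-j$ would both be positive. By (T3),

$$D+i\text{ and }D+C-1-i\text{ are not both negative}\qquad(0\le i<C).\tag{4.9}$$

*Subcase 6a: $w/n\equiv-\varepsilon$.* The index $1$ is negative, so $D+C+1$ is negative by (T1). Since $x(D+C+1)=z+\frac12-\delta-\varepsilon$, we get $z>\varepsilon$.

By (4.8), $z\le x(2)=1-2\varepsilon$, so $\varepsilon<\frac13$. Then $x(3)=1-3\varepsilon<\varepsilon<z$, which forces $D=2$.

If $C\ge3$, then $x(4)=2-4\varepsilon$ and $x(C-1)=\frac12-\delta+\varepsilon$ both exceed $\frac12$. This contradicts (4.9) with $i=2$.

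If $C=2$, then $2\varepsilon=\frac12+\delta$ and $n\ge5$. So $2\varepsilon\le\frac35<n/(n+2)=\theta$, contradicting (E1).

*Subcase 6b: $w/n\equiv\varepsilon$ and $A\ge3$.* The index $2$ is negative. So $D\ge3$, and $z<\varepsilon$ by (4.8).

By (T1), $D+C+2$ is negative, which gives $z>1-2\varepsilon$. Hence $\varepsilon>\frac13$, and $D+1$ is negative.

By (4.9), $D+C-2$ is positive, which gives $z>2\varepsilon-\frac12$. But (4.8) gives $z\le x(3)=3\varepsilon-1<2\varepsilon-\frac12$, a contradiction.

*Subcase 6c: $w/n\equiv\varepsilon$ and $A=2$.* The index $2$ is negative and $C$ is positive, so $C\ge3$.

Since $D+C=n-1$, we have $z=\frac12+\delta-\varepsilon$. So $D+1$ and $D+2$ are negative. By (4.9), $n-3$ and $n-4$ are positive. Then $2,3,4$ are all negative, contradicting (E2).

This exhausts the cases and proves Theorem B. ∎

## 5. Connected sums

**Proposition 5.1.** *Suppose that a connected sum $Y=L_1\#\cdots\#L_t$ of lens spaces other than $S^3$ bounds a topological rational ball. Then the summands can be divided into singletons and pairs with the following properties.*

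- *Each singleton is in the list of Theorem B.*
- *Each pair satisfies $\bar L_i\cong-\bar L_j$. Here, for each member $L$ of the pair, either $\bar L=L$, or $L=\pm L(m^2\nu,m\nu k+1)$ is as in (L1) and $\bar L=\pm L(\nu,1)$.*

*Proof.* Let $W$ be the ball, and let $H_i\cong\mathbb Z/p_i$ be the character group of $L_i$. The characters that extend over $W$ form a subgroup $M\subset\bigoplus H_i$. By duality, $M=M^\perp$ for the linking form.

*Step 1: indecomposable characters.* The *support* of $\chi\in M$ is the set of $i$ with $\chi_i\ne0$. Call a nonzero $\chi\in M$ *indecomposable* if it is not the sum of two nonzero elements of $M$ with disjoint supports. Every element of $M$ is a sum of indecomposable elements with disjoint supports.

Let $\chi$ be indecomposable, with support of size $k$. Attach $k-1$ three-handles to $W$ along connected-sum spheres, so that each boundary component contains exactly one summand from the support.

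The resulting manifold satisfies the hypotheses of Theorem 2.1. Moreover $\eta=0$, by Mayer–Vietoris and the finiteness of each $\pi_1(L_i)$. So

$$\Big|\sum_i\sigma(L_i,\chi_i)\Big|\le2-k.\tag{5.1}$$

In particular, $k\le2$.

*Step 2: the pairing.* Put $M_i=M\cap H_i$ and $m_i=|M_i|$. The projection of $M$ to $H_i$ is $M_i^\perp$. So $p_i=m_i^2\nu_i$, where $\bar H_i=M_i^\perp/M_i$ is cyclic of order $\nu_i$.

By (5.1) and oddness, $\sigma(L_i,\cdot)=\pm1$ on $M_i\setminus\{0\}$. If $\nu_i=1$, this is condition (CG), so Theorem B applies. These summands are the singletons.

The image $\bar M$ of $M$ in $\bigoplus\bar H_i$ is its own annihilator. It has no element with support of size one.

Choose $i$ with $\nu_i>1$ maximal. A generator of $\bar H_i$ is the $i$-th coordinate of some element of $\bar M$. By Step 1, we may take that element to have support $\{i,j\}$. Its two coordinates have the same order, since otherwise some multiple would have support of size one.

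By maximality, $\nu_j=\nu_i$. So this element generates the graph of an isomorphism $f:\bar H_i\to\bar H_j$.

This graph is its own annihilator in $\bar H_i\oplus\bar H_j$. Hence every element of $\bar M$ projects into it, and it splits off from $\bar M$. By induction, all indices with $\nu_i>1$ are paired in this way.

*Step 3: identifying the pairs.* Fix a pair $\{i,j\}$, and put $\nu=\nu_i$. Let $x\in M_i^\perp\setminus M_i$, and let $y$ be any lift of $f(\bar x)$. Then $(x,y)\in M$ is indecomposable, so (5.1) gives

$$\sigma(L_i,x)=-\sigma(L_j,y).\tag{5.2}$$

In particular, $\sigma(L_i,\cdot)$ is constant on each nontrivial coset of $M_i$ in $M_i^\perp$.

If $m_i\ge2$, Lemma 3.3 shows that $L_i$ is as in (L1). It also shows that the induced function on $\bar H_i\setminus\{0\}$ is the signature function of $\bar L_i=\pm L(\nu,1)$. If $m_i=1$, put $\bar L_i=L_i$. Do the same for $j$.

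Now (5.2) and Lemma 3.1 give $\bar L_i\cong-\bar L_j$. ∎

**Proof of Theorem C.** Suppose that $Y$ bounds a topological rational ball, and apply Proposition 5.1. Each singleton bounds a smooth rational ball, by (L2). By (L1), each pair is smoothly rational homology cobordant to $\bar L\,\#-\bar L$, which bounds one. So $Y$ bounds a smooth rational ball.

Now suppose that a connected sum of two-bridge knots is topologically slice. The double cover of $B^4$ branched along a locally flat slice disk is a topological rational ball. Its boundary is the corresponding sum of lens spaces, so Proposition 5.1 applies.

The singleton knots are ribbon by (L2). Two-bridge knots are reversible and are determined by their oriented double branched covers. So, by (L1), ribbon moves turn each pair into a split union of unknots and a knot of the form $\bar K\,\#-\bar K$, which is ribbon. Hence the whole sum is ribbon.

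Both converses are immediate. ∎

**Proof of Corollary D.**

(1) Removing a neighbourhood of an arc from the homology cobordism gives a rational ball with boundary $Y\,\#-Y'$. Its subgroup $M$ is the graph of an isomorphism between the character groups of $Y$ and $Y'$. So every $m_i$ equals $1$, there are no singletons, and each pair has one member on each side. The summands of $Y$ and $Y'$ therefore agree.

(2) Suppose that a nontrivial integer combination of the $L(m^2,1)$, $m\ge3$, bounds a topological rational ball. There are no singletons, since $\sigma_{m^2,1}(m)=3-2m$. No summand has the form in (L1), since $m\nu k+1\not\equiv\pm1\pmod{m^2\nu}$ for the parameters allowed there.

So the summands pair off as $L$ and $-L$. This is impossible: all summands of a given order have the same orientation, and $L(m^2,1)\not\cong-L(m^2,1)$. Finally, each of these lens spaces has a metabolic linking form.

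(3) If $L(m^2,q)$ bounds topologically, then it bounds smoothly by Theorem C, and so it has $m$ vanishing correction terms.

Conversely, the proof of the bound in [JRW] shows that a vanishing correction term has label $i$ with $2i\equiv q-1\pmod m$. If $m$ terms vanish, they fill the coset of the order-$m$ subgroup through the spin structure. By [Gr, Proposition 2.1] and [Li1], $L(m^2,q)$ then bounds a smooth rational ball. ∎

## References

- [AB] M. Atiyah, R. Bott, *The moment map and equivariant cohomology*, Topology 23 (1984).
- [APS] M. Atiyah, V. Patodi, I. Singer, *Spectral asymmetry and Riemannian geometry II*, Math. Proc. Cambridge Philos. Soc. 78 (1975).
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [BJ] D. Borisov, D. Joyce, *Virtual fundamental classes for moduli spaces of sheaves on Calabi–Yau four-folds*, Geom. Topol. 21 (2017).
- [CG] A. Casson, C. Gordon, *Cobordism of classical knots*, in À la recherche de la topologie perdue, Progr. Math. 62 (1986).
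- [Cha] J. C. Cha, *Primary decomposition in the smooth concordance group of topologically slice knots*, arXiv:1910.14629.
- [Do] S. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).
- [EL] M. Eisermann, C. Lamm, *For which triangles is Pick's formula almost correct?*, arXiv:math/0602393.
- [FM] P. Feller, D. McCoy, *On 2-bridge knots with differing smooth and topological slice genera*, arXiv:1508.01431.
- [FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.
- [FS] R. Fintushel, R. Stern, *Rational homology cobordisms of spherical space forms*, Topology 26 (1987).
- [GL] P. Gilmer, C. Livingston, *On embedding 3-manifolds in 4-space*, Topology 22 (1983).
- [Gr] J. Greene, *A note on applications of the d-invariant and Donaldson's theorem*, arXiv:1512.08244.
- [JRW] S. Jabuka, S. Robins, X. Wang, *Heegaard Floer correction terms and Dedekind–Rademacher sums*, arXiv preprint, 2011.
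- [Ki] S.-G. Kim, *Polynomial splittings of Casson–Gordon invariants*, arXiv:math/0102112.
- [KL] S.-G. Kim, C. Livingston, *Nonsplittability of the rational homology cobordism group of 3-manifolds*, Pacific J. Math. 271 (2014).
- [Li1] P. Lisca, *Lens spaces, rational balls and the ribbon conjecture*, Geom. Topol. 11 (2007).
- [Li2] P. Lisca, *Sums of lens spaces bounding rational balls*, Algebr. Geom. Topol. 7 (2007).
- [LN] C. Livingston, S. Naik, *Obstructing 4-torsion in the classical knot concordance group*, arXiv:math/9802071.
- [Ma] G. Matić, *SO(3)-connections and rational homology cobordisms*, J. Differential Geom. 28 (1988).
- [Mi] A. N. Miller, *A note on the topological sliceness of some 2-bridge knots*, arXiv:1507.01616.
- [MS] D. Morrison, G. Stevens, *Terminal quotient singularities in dimensions three and four*, Proc. Amer. Math. Soc. 90 (1984).
- [OT] J. Oh, R. Thomas, *Counting sheaves on Calabi–Yau 4-folds, I*, Duke Math. J. 172 (2023).
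- [Re] M. Reid, *Young person's guide to canonical singularities*, Proc. Sympos. Pure Math. 46 (1987).
- [Ru] D. Ruberman, *Rational homology cobordisms of rational space forms*, Topology 27 (1988).
- [Sl] N. Slater, *Gaps and steps for the sequence nθ mod 1*, Proc. Cambridge Philos. Soc. 63 (1967).
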